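\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[hmargin=30mm,vmargin=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
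\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\begin{document}
\title{Central values of anticyclotomic twists modulo $\ell$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how often the central value of a self-dual Hecke $L$-function of a CM field is nonzero modulo a prime $\ell$ after twisting by the ring class characters of a large modulus $\fc$. When $\fc$ is a power of a fixed prime, this has been studied by Hida, Finis and others. We treat the horizontal problem, in which the prime factors of $\fc$ vary. Under the natural root number condition we show that at least $\Nm\fc^{1/2-\varepsilon}$ of the twisted values are $\ell$-adic units. This holds for every CM field and every weight, and for every $\ell$, ordinary or not, outside an explicit finite set. The proof writes the central values as squares of theta values, and uses a new zero estimate on CM abelian varieties in characteristic $\ell$.
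\end{abstract}

\section{Introduction}

Let $E/\QQ$ be an elliptic curve with complex multiplication by the ring of integers of an imaginary quadratic field $K$. Denote by $\psi_E$ its Hecke character and by $\Omega_E$ its real period. For every ring class character $\chi$ of $K$ the number
\begin{equation}\label{main}
L(\psi_E\chi,1)/\Omega_E
\end{equation}
is algebraic. Fix a prime $\ell$ and a place of $\overline{\QQ}$ above it. The Birch and Swinnerton-Dyer conjecture predicts that the valuation of \eqref{main} measures, up to local terms, a $\chi$-component of the $\ell$-Selmer group of $E$ over the ring class field. One expects this valuation to be zero quite often. The question of this paper is whether the number of $\chi$ of conductor $p$ for which \eqref{main} is a unit tends to infinity with the prime $p$, and how fast.

Much is known about the \emph{vertical} problem, where the conductor runs through the powers of one prime. The model is Washington's theorem \cite{Wa} on Dirichlet $L$-values. For CM fields and ordinary $\ell$, analogues were proved by Hida \cite{Hi}, Hsieh \cite{Hs}, He \cite{He} and Burungale, He, Tian and Ye \cite{BHTY}. For imaginary quadratic fields, Finis \cite{Fi} and Burungale, He, Kobayashi and Ota \cite{BHKO} also allow non-ordinary $\ell$. These results concern characters that lie deep in a fixed tower, and they give no information about characters of prime conductor.

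For the \emph{horizontal} problem, where the modulus is arbitrary, the model is a theorem of Burungale and Sun \cite{BS}. For $\ell\nmid M\varphi(M)$, they bound from below the number of Dirichlet characters modulo $M$ whose $L$-value is prime to $\ell$, and their bound is of size $M^{1/2}$. We know of no earlier power bound for anticyclotomic twists, even for a single elliptic curve.

We obtain the exponent $1/2-\varepsilon$. Let $\eta$ be the quadratic character of $K$ and $N_E$ the conductor of $E$.

\begin{Thm}\label{thm1}
Let $\varepsilon>0$ and let $\ell$ be a prime not dividing $6\prod_{q|N_E}q(q-\eta(q))$. For every sufficiently large prime $p$ with $\ell\nmid p(p-\eta(p))$, one of the following holds:
\begin{enumerate}[(i)]
\item $\psi_E\chi$ has root number $-1$ for all ring class characters $\chi$ of conductor $p$;
\item $L(\psi_E\chi,1)/\Omega_E$ is an $\ell$-adic unit for at least $p^{1/2-\varepsilon}$ of these characters.
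\end{enumerate}
If $E$ has root number $+1$ and $p$ splits in $K$, then (ii) holds.
\end{Thm}

This is a special case of a theorem about arbitrary CM fields and moduli. Let $K$ be a CM field of degree $2d$ and class number $h_K$. Let $F$ be its maximal totally real subfield and $\eta$ the quadratic character of $K/F$, with $\eta(v)=0$ at ramified places. Fix a CM type $\Sigma$ and integers $k=(k_\sigma)_{\sigma\in\Sigma}$ with $k_\sigma\geq0$, and put $m=\sum k_\sigma$. We call a unitary Hecke character $\lambda$ of $K$ \emph{self-dual of type $(\Sigma,k)$} if
\[
\lambda|_{\AAA_F^\times}=\eta,\qquad \lambda_\infty(z)=\prod_{\sigma\in\Sigma}\left(z_\sigma/|z_\sigma|\right)^{2k_\sigma+1}.
\]
For an ideal $\fc$ of $F$, a \emph{ring class character modulo $\fc$} is a Hecke character of $K$ of finite order which is trivial on $\AAA_F^\times$ and on the unit ideles congruent to $1$ modulo $\fc$. There are $\Nm\fc^{1+o(1)}$ of them, where $\Nm\fc=\#(\OO_F/\fc)$.

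Let $R\subset\overline{\QQ}\subset\CC$ be the valuation ring of a place above a prime $\ell$ that is unramified in $K$. The abelian variety $\CC^\Sigma/\Sigma(\OO_K)$ extends to an abelian scheme over $R$, whose invariant differentials have a basis of the form $\Omega_\sigma\,dw_\sigma$, $\sigma\in\Sigma$. The algebraic central value is
\[
S(\lambda)=\frac{\pi^m\,L(1/2,\lambda)}{\prod_{\sigma}\Omega_\sigma^{2k_\sigma+1}},
\]
where the $L$-function has no archimedean factors. It is well defined up to $R^\times$.

\begin{Thm}\label{thm2}
Fix $K$, $(\Sigma,k)$, $\varepsilon>0$, and an ideal $\fn$ of $F$ divisible by all primes above $2$ and above the rational primes that ramify in $K$. There is a constant $C$ with the following property. Suppose that:
\begin{itemize}
\item $\fc$ is an ideal of $F$ prime to $\fn$, with $\Nm\fc\geq C$;
\item $\lambda$ is self-dual of type $(\Sigma,k)$, with root number $+1$ and conductor dividing $\fn\fc$, and at each inert $v|\fc$ the conductor exponent of $\lambda_v$ has the parity of $\ord_v\fc$;
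\item $\ell>m+1$ is a prime not dividing $h_K\prod_{v|\fn\fc}\Nm v\,(\Nm v-\eta(v))$.
\end{itemize}
Then, for each choice of $R$ above $\ell$, we have $S(\lambda\chi)\in R^\times$ for at least $\Nm\fc^{1/2-\varepsilon}$ ring class characters $\chi$ modulo $\fc$.
\end{Thm}

The condition on $\lambda$ is a root number condition. If $\lambda_0$ has conductor dividing $\fn$, and some $\chi_0$ of exact conductor $\fc$ gives root number $+1$, then the theorem applies to $\lambda=\lambda_0\chi_0$. The constant $C$ does not depend on $\ell$, and nothing is assumed about the splitting of $\ell$ in $K$. Taking $\fc=\fp^{2j}$, we also get a power lower bound in the tower at a prime $\fp$ of any degree, split or inert. We expect a positive proportion of the values with root number $+1$ to be units, but our method does not go beyond the exponent $1/2$.

\bigskip

The proof has two steps. In the first we write $S(\lambda\chi)$ as the square of a theta value. Formulas of this kind go back to Rodriguez-Villegas and Zagier \cite{RVZ}, and were obtained for CM fields by Yang \cite{Ya}. The inner product formula gives the square of an absolute value. This is not enough, since complex conjugation need not preserve $R$. We get a true square by comparing the theta value with its conjugate, as is done for particular families in \cite{RVZ} and by Rosu \cite{Ro}. It follows that the number of units is at least the rank modulo $\ell$ of a torus orbit of linear forms on a space of theta functions. The use of Mumford's theory \cite{Mu} to study these values modulo $\ell$ is due to Finis \cite{Fi}.

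In the second step we bound this rank. The theta functions are the sections of a line bundle of degree about $\Nm\fc$ on a CM abelian variety $A$, and the linear form attached to an ideal $\fa$ is essentially a sum of evaluations over $A[\fa]$. Separating such sums by their supports is an idea related to Sinnott's proof \cite{Si} of Washington's theorem. For $d=1$ it only requires counting zeros on a curve. For $d>1$ we need to know that the subgroups $A[\fa]$ do not all lie on a divisor of small degree in characteristic $\ell$. We prove this in Section \ref{zero}.

\section{Background}

We keep the hypotheses of Theorem \ref{thm2}. In particular $\ell$ is odd, unramified in $K$, and prime to the conductor of $\lambda$. Implied constants depend only on $K$, $k$, $\fn$ and $\varepsilon$. We denote by $\fm$ the maximal ideal of $R$, and write $a\sim b$ if $a\in R^\times b$. A function is \emph{primitive} if it takes values in $R$ and is nonzero modulo $\fm$.

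Let $T$ be the torus of elements of norm one in $K/F$, and $T_v^0$ the maximal compact subgroup of $T(F_v)$. For $v|\fn\fc$, the finite quotients of $T_v^0$ have order prime to $\ell$. The group $T(\AAA_F)/T(F)\prod_vT_v^0$ is a quotient of the class group of $K$ by $z\mapsto z/\bar z$, so its order $h_T$ is also prime to $\ell$.

\subsection{The Weil representation}

Let $\tau\in K^\times$ satisfy $\bar\tau=-\tau$. We write elements of $\AAA_K$ as $w=x\tau+y$ with $x,y\in\AAA_F$, and put
\[
\langle w,w'\rangle=xy'-x'y=\Tr_{K/F}\left(w\bar w'/2\tau\right).
\]
Let $\psi$ be the standard character of $\AAA_F/F$. Additive measures are self-dual. The Heisenberg group acts on the Schwartz space $\cS(\AAA_F)$ by
\[
\rho(w)\phi(u)=\psi(yu+xy/2)\phi(u+x),\qquad \rho(w)\rho(w')=\psi(\langle w,w'\rangle/2)\rho(w+w').
\]
Let $\omega=\otimes\omega_v$ be the Weil representation of $T(\AAA_F)$ with splitting character $\lambda$ (see \cite{Ku}, \cite{HKS}, \cite{Ya}). It is unitary and satisfies $\omega(t)\rho(w)\omega(t)^{-1}=\rho(tw)$. The functional $\Theta(\phi)=\sum_{u\in F}\phi(u)$ is invariant under $\rho(K)$ and $\omega(T(F))$. We use the following standard properties.

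\begin{enumerate}
\item[(W1)] For $t=a+b\tau\in T(F_v)$ with $b\neq0$,
\[
\omega_v(t)\phi(u)=\gamma(t)|b|_v^{-1/2}\int_{F_v}\psi_v\left(-\frac{au^2-2uu'+au'^2}{2b}\right)\phi(u')\,du',
\]
while $\omega_v(\pm1)\phi(u)=\gamma(\pm1)\phi(\pm u)$. Here $\gamma(t)$ is a root of unity times a value of $\lambda_v$. So for finite $v\nmid\ell$, the operator $\omega_v(t)$ preserves the $R$-valued functions.

\item[(W2)] If $v$ splits, a change of polarization $I$ carries $\omega_v$ to the action $f(u)\mapsto\nu(t)|t|_v^{1/2}f(tu)$ of $T(F_v)\cong F_v^\times$ on $\cS(F_v)$, where $\lambda_v=(\nu,\nu^{-1})$. The operator $I$ is unitary. Its kernel is a quadratic phase, as in (W1), times a power of $\Nm v^{1/2}$. So for $v\nmid\ell$, both $I$ and its complex conjugate are bijections on the $R$-valued functions.

\item[(W3)] If $v\nmid\fn$ is finite and the splitting character is unramified at $v$, then the vector fixed by a self-dual $\OO_{K,v}$-lattice is also fixed by the unitary group of that lattice. This holds for hermitian spaces of any dimension, and the Weil representation of an orthogonal sum restricts to the tensor product. Changing the splitting character from $\mu$ to $\lambda_v$ multiplies $\omega_v(z/\bar z)$ by $(\lambda_v/\mu)(z)^{\pm1}$.
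\end{enumerate}

The kernel in (W1) is symmetric and the operator is unitary. Therefore
\begin{equation}\label{real}
\overline{\omega(t)\phi}=\omega(t^{-1})\bar\phi .
\end{equation}

\subsection{The choice of $\tau$}

We use the epsilon dichotomy for $U(1)\times U(1)$ (\cite{HKS}; see also \cite[Theorem 1.2]{BFG}). At a non-split place $v$ there are two classes of $\tau$ modulo local norms, and for exactly one of them $\omega_v$ has a nonzero $T(F_v)$-invariant vector. This class is given by the local root number of $\lambda_v$, and the local classes come from a global $\tau$ exactly when the global root number is $+1$. At an inert $v\nmid\fn$, the condition is that $\ord_v\tau$ has the parity of the conductor exponent of $\lambda_v$. At the real places, the condition prescribes one common sign for the numbers $y_\sigma=\operatorname{Im}\sigma(\tau)$, $\sigma\in\Sigma$.

We fix such a $\tau$. Replacing $\Sigma$ by its conjugate does not change the periods, so we may assume $y_\sigma>0$. After multiplying $\tau$ by a norm, we may also assume that it is a unit at all places above $\ell$.

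For $j\in\ZZ_{\geq0}^\Sigma$ let $\phi_j\in\cS(F_\infty)$ be the real Hermite function
\[
\phi_j(u)=\prod_\sigma\left((2\pi u_\sigma)^{j_\sigma}+\text{lower terms}\right)e^{-\pi y_\sigma u_\sigma^2}.
\]
The group $T(F_\infty)$ acts on $\phi_j$ by $\prod_\sigma t_\sigma^{\pm(j_\sigma-k_\sigma)}$. In particular $\phi_k$ is invariant, and
\begin{equation}\label{hermite}
\|\phi_k\|^2=\prod_\sigma k_\sigma!\,(\pi/y_\sigma)^{k_\sigma}(2y_\sigma)^{-1/2}\sim\pi^m .
\end{equation}

\subsection{The lattice}

Let $W$ be the Schwartz space of the finite adeles of $F$. Let $W_R\subset W$ consist of the $R$-valued functions whose component at $\ell$ is the characteristic function of $\OO_F\otimes\ZZ_\ell$. We call a fractional ideal $\Lambda$ of $K$ \emph{admissible} if it is prime to $\ell$ and $\Tr_{F/\QQ}\langle\Lambda,\Lambda\rangle\subset2\ZZ$. Its dual lattice is $\Lambda^\vee=2\tau\fd_K^{-1}\bar\Lambda^{-1}$, where $\fd_K$ is the different.

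The map $\rho$ is a homomorphism on $\Lambda\otimes\widehat\ZZ$, and we denote its invariants by $W^\Lambda$ and $W_R^\Lambda$. The space $W^\Lambda=\otimes_vW_v^\Lambda$ has dimension $[\Lambda^\vee:\Lambda]^{1/2}$, which is prime to $\ell$. The operators $\rho(x)$, $x\in\Lambda^\vee/\Lambda$, are orthogonal for the trace form, so
\begin{equation}\label{span}
\End_R(W_R^\Lambda)=\bigoplus_{x\in\Lambda^\vee/\Lambda}R\,\rho(x).
\end{equation}
The same holds for each local factor.

\begin{Lem}\label{lattice}
There is an admissible $\Lambda$ with $\Lambda^\vee=(\fs\fc)^{-1}\Lambda$, where $\fs$ is an integral ideal of $K$ dividing a bounded power of $\fn$, such that:
\begin{enumerate}[(i)]
\item for $v|\fn$, the space $W_v^\Lambda$ contains a nonzero vector fixed by $U_v=T_v^0$;
\item for finite $v\nmid\fn$, the group $U_v=\{t\in T_v^0:t\equiv1\bmod\fc\}$ acts trivially on $W_v^\Lambda$.
\end{enumerate}
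\end{Lem}

\begin{proof}
For $v|\fn$, a nonzero $T_v^0$-invariant vector exists by the choice of $\tau$ or by (W2). It is fixed by every small enough $\Lambda_v$. As $\lambda$ and $\tau$ vary, the pairs $(\rho,\omega_v|_{T_v^0})$ fall into finitely many classes up to isometries of $K_v$, because the conductor of $\lambda_v$ is bounded. So we can take $[\Lambda_v^\vee:\Lambda_v]$ bounded.

For $v\nmid\fn$ we need $\Lambda_v\bar\Lambda_v=\tau\fc\OO_{K,v}$. This can be solved at split places, and at inert places by the parity hypothesis. Where $\tau\fc$ is a unit, in particular above $\ell$, we take $\Lambda_v=\OO_{K,v}$.

For $v\nmid\fn\fc$, (ii) is (W3). Let $v|\fc$ and $t\in U_v$. Since $(t-1)\Lambda_v^\vee\subset\Lambda_v$, the operator $\omega_v(t)$ commutes with $\rho(\Lambda_v^\vee)$ on $W_v^\Lambda$, so it is a scalar there. We have $t=z/\bar z$ with $z=(1+t)/2\equiv1\bmod\fc$, so this scalar does not change if we use an unramified splitting character. Choose $\beta\in\OO_{K,v}^\times$ with $\beta\bar\beta=-1$. The lattice
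\[
\{(w,w')\in\Lambda_v^\vee\times\Lambda_v^\vee:\ w'\equiv\beta w\bmod\Lambda_v\}
\]
is self-dual and stable under $(t,1)$, and its fixed vector lies in $W_v^\Lambda\otimes W_v^\Lambda$. By (W3) the scalar is $1$.
\end{proof}

\subsection{Theta functions}\label{thetas}

For $\phi\in W$ and $w\in\CC^\Sigma$ put
\[
\vartheta_\phi(w)=\sum_{u\in F}\phi(u)\exp\Big(\pi i\sum_\sigma\left(\sigma(\tau u^2)+2\sigma(u)w_\sigma\right)\Big).
\]
For admissible $\Lambda$, the map $\phi\mapsto\vartheta_\phi$ identifies $W^\Lambda$ with the sections of a symmetric ample line bundle $\cL_\Lambda$ on $A_\Lambda=\CC^\Sigma/\Sigma(\Lambda)$, with Riemann form $\Tr_{F/\QQ}\langle\,,\rangle$. For $x\in\Lambda^\vee$, the operator $\rho(x)$ lifts the translation by $-x$. By CM theory, $A_\Lambda$ extends to an abelian scheme $\cA_\Lambda$ over $R$ with an action of $\OO_K$, and symmetric line bundles extend to it.

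Let $x$ be an $R$-point of $\cA_\Lambda$, with ideal sheaf $I_x$. A \emph{derivative of order $m$ at $x$} is a linear form $\cL_\Lambda/I_x^{m+1}\cL_\Lambda\to R$ whose restriction to $I_x^m\cL_\Lambda/I_x^{m+1}\cL_\Lambda$ is nonzero modulo $\fm$. We call this restriction its \emph{symbol}. A derivative gives a linear form on global sections. The following is proved in the Appendix.

\begin{Prop}\label{integral}
There is a constant $c_k$ with $c_k^2\sim\pi^{-d}\prod_\sigma\Omega_\sigma^{2k_\sigma+1}$ such that
\[
\theta(\phi)=c_k^{-1}\Theta(\phi_k\otimes\phi)
\]
takes values in $R$ on $W_R$. For every admissible $\Lambda$, the model of $\cL_\Lambda$ can be normalized so that $H^0(\cA_\Lambda,\cL_\Lambda)=W_R^\Lambda$. If $w$ is a finite adele of $K$ with $w_\ell=0$, then $\theta\circ\rho(w)$ is given on $W_R^\Lambda$ by a derivative of order $m$ at the torsion point $-w\in K/\Lambda$.
\end{Prop}

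\section{$S(\lambda\chi)$ as a square}

From now on $\Lambda$ is the lattice of Lemma \ref{lattice}. For finite $v\nmid\fn\fc$, let $\phi_v^0$ be a primitive vector in the line $W_v^\Lambda$. We take it to be the characteristic function of $\OO_{F,v}$ when $\Lambda_v=\OO_{K,v}$. Let $\cW\subset W_R$ be the $R$-span of the tensors $\otimes\phi_v$ with $\phi_v$ any $R$-valued function for $v|\fn\fc$, and $\phi_v=\phi_v^0$ otherwise. It contains $W_R^\Lambda$.

Consider the finite group $\Gamma=T(\AAA_F)/T(F)T(F_\infty)\prod_vU_v$. For a character $\xi$ of $\Gamma$ and $\phi\in W$ we define
\[
P_\xi(\phi)=c_k^{-1}\int_{T(F)\backslash T(\AAA_F)}\Theta\big(\omega(t)(\phi_k\otimes\phi)\big)\,\xi(t)^{-1}dt,
\]
with the measure of total mass $1$. The goal of this section is the following statement.

\begin{Thm}\label{square}
There is an injection $\xi\mapsto\chi_\xi$ from the characters of $\Gamma$ to the ring class characters modulo $\fc$ with the following property. We have $P_\xi(\cW)\subset R$, and if $P_\xi(\cW)\not\subset\fm$ then $S(\lambda\chi_\xi)\in R^\times$.
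\end{Thm}

\subsection{The inner product formula}

We take $\chi=\chi_\xi$ to be $z\mapsto\xi(z/\bar z)^{\pm1}$. The sign is fixed by the convention for the splitting, and plays no role. By the definition of the groups $U_v$, this is a ring class character modulo $\fc$, and it determines $\xi$.

Give $T(F_v)$ the measure with $\vol(T_v^0)=1$, and let $w_K$ be the number of roots of unity in $K$. For pure tensors $\phi,\phi'\in W$, the Rallis inner product formula for $U(1)\times U(1)$ reads
\begin{equation}\label{rallis}
|c_k|^2P_\xi(\phi)\overline{P_\xi(\phi')}=\frac{w_K}{2h_T}\,\frac{L(1/2,\lambda\chi)}{L(1,\eta)}\,\|\phi_k\|^2\prod_{v<\infty}Z_v(\phi_v,\phi_v'),
\end{equation}
where
\[
Z_v(\phi_v,\phi_v')=\frac{L_v(1,\eta)}{L_v(1/2,\lambda\chi)}\int_{T(F_v)}\big(\omega_v(t)\phi_v,\phi_v'\big)_{L^2}\,\xi_v(t)^{-1}dt ,
\]
and $Z_v=1$ for unramified data (see \cite{Ya}). The factor $2$ is the constant of the Siegel--Weil formula \cite{Ic}. The factor $w_K/h_T$ compares the global measure with the product of the local ones.

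The functional $\Theta$ and the function $\phi_k$ are real. Using \eqref{real} and the substitution $t\mapsto t^{-1}$, we get $\overline{c_kP_\xi(\bar\phi)}=c_kP_\xi(\phi)$. We apply \eqref{rallis} to $\phi$ and $\bar\phi'$, and put $B_v(\phi_v,\phi_v')=Z_v(\phi_v,\bar\phi_v')$. The class number formula gives $L(1,\eta)\sim\pi^d$, and $w_K/2h_T$ is a unit. With \eqref{hermite} and the value of $c_k^2$ we obtain
\begin{equation}\label{bilinear}
P_\xi(\phi)P_\xi(\phi')\sim S(\lambda\chi)\prod_{v<\infty}B_v(\phi_v,\phi_v').
\end{equation}

\subsection{The local factors}

\begin{Lem}\label{local}
Assume $P_\xi\neq0$. For $v\nmid\fn\fc$, the number $B_v(\phi_v^0,\phi_v^0)$ is a unit. For $v|\fn\fc$, the form $B_v$ takes values in $R$ on $R$-valued functions, and one of these values is a unit.
\end{Lem}

\begin{proof}
Above $\ell$ the data are unramified and $\phi_v^0$ is real, so the factor is $1$. Let $v\nmid\ell$. The volumes of balls in $F_v$ are then units.

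Suppose that $v$ is not split, and let $e_\xi$ be the projector onto the $\xi_v$-eigenspace of the compact group $T(F_v)$. Then
\[
B_v(\phi,\phi')=\frac{L_v(1,\eta)}{L_v(1/2,\lambda\chi)}\int_{F_v}(e_\xi\phi)(u)\,\phi'(u)\,du .
\]
The ratio of $L$-factors is $1$, unless $v$ is inert and $\lambda\chi$ is ramified at $v$. In that case $v|\fn\fc$ and the ratio is the unit $\Nm v/(\Nm v+1)$. For $v\nmid\fn\fc$, the vector $\phi_v^0=e_\xi\phi_v^0$ is a unit multiple of the characteristic function of a lattice, and the claim follows. For $v|\fn\fc$, the projector $e_\xi$ preserves the $R$-valued functions, and it is nonzero by \eqref{rallis}. Its image therefore contains a primitive function, which pairs to a unit with the characteristic function of a suitable ball.

Suppose that $v$ is split. With the notation of (W2), put $f=I\phi$, $g=\overline{I\bar\phi'}$ and $\nu_1=\nu\xi_v^{-1}$. The substitution $t\mapsto t/u$ gives
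\[
B_v(\phi,\phi')=\vol(\OO_{F,v})\,\zeta(f,\nu_1)\,\zeta(g,\nu_1^{-1}),\qquad
\zeta(f,\nu_1)=\frac{1}{L(1/2,\nu_1)}\int_{F_v^\times}f(t)\nu_1(t)|t|_v^{1/2}d^\times t .
\]
For $v|\fn\fc$, the functions $f$ and $g$ range over all $R$-valued functions. Since $\Nm v-1$ is a unit, the normalized Tate integral maps these onto $R$. For $v\nmid\fn\fc$, the character $\nu_1$ is unramified. The vectors $\phi_v^0$ and $\bar\phi_v^0$ are fixed by the self-dual $\OO_{K,v}$-lattices $\Lambda_v$ and $\bar\Lambda_v$. So $f$ and $g$ are multiples of characteristic functions of lattices. They are primitive by (W2), and both integrals are units.
\end{proof}

\begin{proof}[Proof of Theorem \ref{square}]
Let $\phi\in\cW$. The integrand in $P_\xi(\phi)$ is invariant under $T_v^0$ for all $v\nmid\fn\fc$, so it factors through a finite group of order prime to $\ell$. By weak approximation, this group has representatives $t$ with $t_\infty=1$ and $t_\ell=1$. For these $\omega(t)\phi\in W_R$ by (W1). Proposition \ref{integral} gives $P_\xi(\phi)\in R$.

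Suppose that $P_\xi(\phi)$ is a unit for some $\phi\in\cW$, which we may take to be a pure tensor. Applying \eqref{bilinear} to vectors for which all $B_v$ are units, we get $S(\lambda\chi)\in R$. Applying it to $\phi'=\phi$, we see that $S(\lambda\chi)$ divides a unit.
\end{proof}

\section{The rank of the torus orbit}\label{rank}

In this section we prove the following bound. Together with Theorem \ref{square}, it gives Theorem \ref{thm2}.

\begin{Thm}\label{count}
For $\Nm\fc$ large, there are at least $\Nm\fc^{1/2-\varepsilon}$ characters $\xi$ of $\Gamma$ with $P_\xi(\cW)\not\subset\fm$.
\end{Thm}

Let $A$ be the special fibre of $\cA_\Lambda$, an abelian variety over the algebraically closed field $R/\fm$. Let $\cL$ be the restriction of $\cL_\Lambda$ to it, so that $H^0(A,\cL)=W_R^\Lambda\otimes R/\fm$. For an integral ideal $\fb$ of $K$ prime to $\ell$, reduction identifies $\fb^{-1}\Lambda/\Lambda$ with the subgroup $A[\fb]$, of order $\Nm\fb=\#(\OO_K/\fb)$.

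\subsection{Line bundles on $A$}\label{bundles}

In each ideal class of $K$ we fix two integral ideals of coprime norms. One of the two is prime to $\ell$. Multiplying by it and using the unit theorem, we see that every $\fb$ as above contains an element $\alpha$ such that
\begin{equation}\label{balanced}
\alpha\text{ is prime to }\ell,\qquad |\sigma(\alpha)|^2\ll\Nm\fb^{1/d}\quad\text{for all }\sigma.
\end{equation}

Write $\Lambda=a\fa_0$ with $\fa_0$ in our finite list. On $\CC^\Sigma/\Sigma(\fa_0)\cong A_\Lambda$, the Riemann form of $\cL_\Lambda$ is $\Tr_{K/\QQ}(\kappa w\bar w')$ with $\kappa=a\bar a/2\tau$. The element $\kappa$ generates $\fs\fc(\fd_K\fa_0\bar\fa_0)^{-1}$. After multiplying $a$ by a unit, we therefore have $|\sigma(\kappa)|\asymp\Nm\fc^{1/d}$ for all $\sigma$.

For each $\fa_0$ we fix a symmetric line bundle $\cM$, the fourth power of an ample bundle, whose hermitian form $h_\cM$ on $\CC^\Sigma$ is diagonal. We use the same letter for its reduction, which is very ample on $A$. Then
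\begin{equation}\label{forms}
(\cM^d)\ll1,\qquad h_\cL\gg\Nm\fc^{1/d}\,h_\cM,\qquad h_{\alpha^*\cM}\leq\max_\sigma|\sigma(\alpha)|^2\,h_\cM .
\end{equation}
Ampleness and intersection numbers are the same on both fibres of an abelian scheme, so we may read them from the hermitian forms.

\begin{Lem}\label{sections}
\begin{enumerate}[(i)]
\item If $\alpha\in\OO_K$ is prime to $\ell$, the sections of $\alpha^*\cM$ take arbitrary values on $A[\alpha]$.
\item A tensor product of two ample line bundles on $A$ has no base points.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) We have $\alpha_*\alpha^*\cM=\bigoplus\cM\otimes\mathcal P$, where $\mathcal P\in\Pic^0(A)$ runs through the bundles attached to the characters of $A[\alpha]$. Each summand is a translate of $\cM$, so it is generated by its sections at $0$.

(ii) Write $\cN_1\otimes\cN_2=(\cN_1\otimes\mathcal P)\otimes(\cN_2\otimes\mathcal P^{-1})$ with $\mathcal P\in\Pic^0(A)$ general. The two factors are general translates of $\cN_1$ and $\cN_2$, so each has a section which is nonzero at a given point.
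\end{proof}

We will also use the following zero estimate, whose proof is given in Section \ref{zero}.

\begin{Thm}\label{estimate}
Let $0<\delta<1/8$, let $n$ be large in terms of $K$ and $\delta$, and put $Q=n^\delta$. Let $\cQ$ be a set of at least $Q/(\log Q)^2$ prime ideals of $K$ whose norms are distinct prime numbers in $[Q,2Q]$, different from $\ell$. Let $s$ be a nonzero section of $\cM^n$ and let $x_0\in A$. Then there is a product $\fa$ of distinct primes of $\cQ$ with
\[
\Nm\fa\leq n^{d/2+4d\delta}
\]
such that $s$ does not vanish identically on $x_0+A[\fa]$.
\end{Thm}

\subsection{The linear forms $u_\fa$}

Fix $\delta<\min(1/8,\varepsilon/4)$. By \eqref{forms} we can choose an integer $n\asymp\Nm\fc^{1/d}$ such that
\begin{equation}\label{choice}
h_\cL>(m+1)(2n+1)\,h_\cM .
\end{equation}
Put $Q=n^\delta$. There are $\gg Q/\log Q$ rational primes in $[Q,2Q]$ that split completely in $K$, and only $O(\log n)$ of them divide $\ell\Nm(\fn\fc)$. We form $\cQ$ by choosing one prime of $K$ above each of the others.

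Let $\fq\in\cQ$ lie above the place $v$ of $F$, and choose $t_\fq\in T(F_v)$ with $t_\fq\OO_{K,v}=\fq^{-1}\bar\fq\,\OO_{K,v}$. We claim that
\begin{equation}\label{hecke}
\omega_v(t_\fq)\phi_v^0\sim\sum_{y\in\fq^{-1}\Lambda_v/\Lambda_v}\rho(y)\phi_v^0,
\end{equation}
where the representatives $y$ lie in the isotropic line $K_\fq\subset K_v$. Indeed, both sides are fixed by the self-dual lattice $\fq^{-1}\bar\fq\Lambda_v$, so they are proportional. The left side is primitive by (W1). The right side is primitive because its average over $\rho(\Lambda_v)$ is $\phi_v^0$.

Let $e$ be the projector of $W^\Lambda$ onto the invariants of $\prod_{v|\fn}T_v^0$. It preserves $W_R^\Lambda$ and acts only at the places dividing $\fn$. By \eqref{span},
\begin{equation}\label{projector}
e=\sum_{x\in\fs^{-1}\Lambda/\Lambda}a(x)\rho(x),\qquad a(x)\in R,
\end{equation}
with representatives $x$ supported at those places. By Lemma \ref{lattice}(i), $e$ is a nonzero idempotent, so it is nonzero modulo $\fm$. We fix $x_0\in A[\fs]$ such that $a(-x_0)$ is a unit.

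For a product $\fa$ of distinct primes of $\cQ$, put $t_\fa=\prod_{\fq|\fa}t_\fq$ and define a linear form on $H^0(A,\cL)$ by
\[
u_\fa(\phi)=\theta\big(\omega(t_\fa)e\phi\big)\bmod\fm,\qquad\phi\in W_R^\Lambda .
\]
We describe $u_\fa$ in two ways. By Lemma \ref{lattice}, $e\phi$ is fixed by all the groups $U_v$. Fourier inversion on $\Gamma$ gives
\begin{equation}\label{spectral}
u_\fa(\phi)=\sum_\xi\xi(t_\fa)P_\xi(e\phi)\bmod\fm .
\end{equation}
On the other hand, \eqref{hecke}, \eqref{projector} and Proposition \ref{integral} give
\begin{equation}\label{geometric}
u_\fa=\sum_{x\in A[\fs]}\ \sum_{y\in A[\fa]}a(-x)\,\partial_{x+y},
\end{equation}
where $\partial_{x+y}$ is the reduction of a derivative of order $m$ at $x+y$. The points $x+y$ are distinct, and they make up $A[\fs\fa]$.

\subsection{Proof of Theorem \ref{count}}

Put $D=n^{d/2+4d\delta}$, and let $u_{\fa_1},\dots,u_{\fa_r}$ be a basis of the span of the forms $u_\fa$ with $\Nm\fa\leq D$, chosen among them. By \eqref{spectral}, the number of $\xi$ with $P_\xi(\cW)\not\subset\fm$ is at least $r$. We will show that
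\[
r\geq\frac{n^d}{D\Nm\fs}\gg\Nm\fc^{1/2-4\delta},
\]
which proves the theorem.

Suppose not. Then the union of the groups $A[\fs\fa_i]$ has fewer than $n^d\leq\dim H^0(A,\cM^n)$ points, so some nonzero section $s$ of $\cM^n$ vanishes on it. By Theorem \ref{estimate}, there are an ideal $\fa$ with $\Nm\fa\leq D$ and a point $x_1\in x_0+A[\fa]$ with $s(x_1)\neq0$.

Choose $\alpha\in\fs\fa$ as in \eqref{balanced}. Then $|\sigma(\alpha)|^2\ll n^{1/2+4\delta}$, so $|\sigma(\alpha)|^2\leq n$ for $n$ large. We choose three more sections.
\begin{itemize}
\item By Lemma \ref{sections}(i), there is a section $s_1$ of $\alpha^*\cM$ which is nonzero at $x_1$ and vanishes at all other points of $A[\fs\fa]$.
\item Since $\cM$ is very ample, there is a section $s_2$ of $\cM^m$ which vanishes to order $m$ at $x_1$ and has any prescribed leading term there. We choose a leading term on which the symbol of $\partial_{x_1}$ is nonzero.
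\item By \eqref{forms} and \eqref{choice}, the bundle $\cL\otimes(\cM^n\otimes\alpha^*\cM)^{-(m+1)}\otimes\cM^{-m}$ is the product of $\cM$ and an ample bundle. By Lemma \ref{sections}(ii), it has a section $s_3$ with $s_3(x_1)\neq0$.
\end{itemize}
The section $\phi=(ss_1)^{m+1}s_2s_3$ of $\cL$ vanishes to order greater than $m$ on every $A[\fs\fa_i]$. So $u_{\fa_i}(\phi)=0$ for all $i$, by \eqref{geometric}. In $u_\fa(\phi)$ only the term at $x_1$ survives, and it equals $a(-x_0)\partial_{x_1}(\phi)\neq0$. Thus $u_\fa$ is not in the span of the $u_{\fa_i}$, a contradiction. \qed

\subsection{The case of elliptic curves}

We deduce Theorem \ref{thm1}. Here $F=\QQ$, $h_K=1$ and $k=0$, and we take $\fn=(2N_E)$ and $\fc=(p)$. The unitary normalization $\lambda_0$ of $\psi_E$ is self-dual, and has the same root number as $E$. The N\'eron lattice of $E$ has the form $\Omega\OO_K$. The ratio $\Omega_E/\Omega$ is an element of $\OO_K$ dividing $2\fd_K$, so $S(\lambda_0\chi)\sim L(\psi_E\chi,1)/\Omega_E$.

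If (i) fails, we apply Theorem \ref{thm2} to $\lambda=\lambda_0\chi_0$, where $\chi_0$ has conductor $p$ and gives root number $+1$. If $E$ has root number $+1$ and $p$ splits, we apply it to $\lambda_0$. The only ring class character modulo $p$ whose conductor is not $p$ is the trivial one, so (ii) follows in both cases.

\section{The zero estimate}\label{zero}

We now prove Theorem \ref{estimate}. As in the zero estimates of transcendence theory (see Philippon \cite{Ph}), we intersect translates of a divisor until nothing is left. To reach the exponent $d/2$, we follow the components of all dimensions at once by means of a single weight.

Let $H$ be the zero set of $s$. For an irreducible closed $Y\subset A$, put $\deg Y=(\cM^{\dim Y}\cdot Y)$. This is a positive integer, invariant under translation. In this section implied constants depend only on $K$ and $\delta$.

\subsection{Three lemmas}

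The first lemma is the usual refined B\'ezout inequality.

\begin{Lem}\label{bezout}
Let $V\subset A$ be irreducible and closed, and let $X$ be an intersection of translates of $H$. Then
\[
\sum_Y\deg Y\cdot n^{\dim Y}\leq\deg V\cdot n^{\dim V},
\]
where $Y$ runs through the irreducible components of $V\cap X$.
\end{Lem}

\begin{proof}
We use induction on $\dim V$. The claim is clear if $V\subset X$. Otherwise one of the translates $H'$ does not contain $V$. The components $V_i$ of $V\cap H'$ have dimension $\dim V-1$, and $\sum\deg V_i\leq n\deg V$. Every component of $V\cap X$ is a component of some $V_i\cap X$.
\end{proof}

\begin{Lem}\label{subgroup}
If a translate $H'$ of $H$ contains $A[\fb]$, with $\fb$ prime to $\ell$, then $\Nm\fb\ll n^d$.
\end{Lem}

\begin{proof}
Take $\alpha\in\fb$ as in \eqref{balanced}. Since $\cM$ is very ample, there are divisors $\Delta_1,\dots,\Delta_{d-1}\in|\cM|$ through $0$ whose common intersection with $\alpha(H')$ is finite. Then $H'\cap\bigcap_i\alpha^{-1}(\Delta_i)$ is finite and contains $A[\fb]$. By \eqref{forms},
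\[
\Nm\fb\leq n\,\big(\cM\cdot(\alpha^*\cM)^{d-1}\big)\ll n\Nm\fb^{(d-1)/d}.\qedhere
\]
\end{proof}

The third lemma is a form of Han's entropy inequality. In a product of sets, a \emph{line in direction $i$} is obtained by fixing all coordinates except the $i$-th.

\begin{Lem}\label{han}
Let $\cS$ be a nonempty subset of a finite product of finite sets. There are at most $|\cS|\log_2|\cS|$ pairs $(z,i)$ with $z\in\cS$ such that the line through $z$ in direction $i$ contains another point of $\cS$.
\end{Lem}

\begin{proof}
Let $z=(z_i)$ be uniformly distributed on $\cS$, and let $\mathbf H$ denote entropy in bits. Then
\[
\log_2|\cS|=\sum_i\mathbf H(z_i\mid z_j,\ j<i)\geq\sum_i\mathbf H(z_i\mid z_j,\ j\neq i).
\]
The $i$-th term on the right is the mean of $\log_2$ of the number of points of $\cS$ on the line through $z$ in direction $i$. So it is at least the probability that this number exceeds $1$.
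\end{proof}

\subsection{Intersecting translates}

Put $Z=\bigcup_{\fq\in\cQ}(A[\fq]\setminus\{0\})$, so that $|Z|\gg Q^2/(\log n)^2$. We define
\[
X_0=H,\qquad X_{j+1}=\{x\in A:\ x+Z\subset X_j\}.
\]
Each $X_j$ is an intersection of translates of $H$. By Lemma \ref{bezout} with $V=A$, it has $O(n^d)$ irreducible components. We give an irreducible closed $Y$ the weight
\[
\wt(Y)=\deg Y\cdot(nQ^2)^{\dim Y},
\]
and let $\wt(X_j)$ be the sum of the weights of the components of $X_j$.

\begin{Prop}\label{decay}
For $n$ large, $\wt(X_{j+1})\ll(\log n)^3Q^{-2}\wt(X_j)$.
\end{Prop}

\begin{proof}
Consider the pairs $(Y,y)$ with $Y$ a component of $X_{j+1}$ and $y\in Z$. We give such a pair the weight $\wt(Y)$, so that the total weight is $|Z|\wt(X_{j+1})$. We always have $Y+y\subset X_j$. Call the pair \emph{maximal} if $Y+y$ is a component of $X_j$.

We first bound the pairs that are not maximal. Fix $y$. If $(Y,y)$ is not maximal, then $Y+y$ is properly contained in a component $V$ of $X_j$, and it is a component of $V\cap(X_{j+1}+y)$. Since $\dim Y\leq\dim V-1$, Lemma \ref{bezout} shows that the $Y$ belonging to a given $V$ have total weight at most
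\[
Q^{2(\dim V-1)}\deg V\cdot n^{\dim V}=Q^{-2}\wt(V).
\]
So the pairs that are not maximal have total weight at most $|Z|Q^{-2}\wt(X_j)$.

We now bound the maximal pairs. The group $G=\bigoplus_{\fq\in\cQ}A[\fq]$ acts by translation on the irreducible closed subsets of $A$, and the weight is constant on each orbit. Fix an orbit that contains a component of $X_{j+1}$. Let $\cS$ be the set of components of $X_{j+1}$ in this orbit, and $\cS'$ the set of components of $X_j$ in it.

Since $G$ has squarefree order, the stabilizer of a point of the orbit is $\bigoplus_{\fq\in\cQ_0}A[\fq]$ for some $\cQ_0\subset\cQ$. This subgroup lies in a translate of $H$. Lemma \ref{subgroup} gives $Q^{|\cQ_0|}\ll n^d$, so $|\cQ_0|\ll1$. We identify the orbit with $\prod_{\fq\notin\cQ_0}A[\fq]$. The maximal pairs $(Y,y)$ with $Y\in\cS$ and $y\in A[\fq]$ are of two kinds.

\begin{itemize}
\item Either $\fq\in\cQ_0$, or the line through $Y$ in direction $\fq$ contains another point of $\cS$. By Lemma \ref{han} there are $O(|\cS|\log n)$ such choices of $(Y,\fq)$, and each allows at most $2Q$ values of $y$.

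\item We have $\fq\notin\cQ_0$, and $Y$ is the only point of $\cS$ on its line in direction $\fq$. Then $(Y,y)$ is determined by $(Y+y,\fq)$. The point $Y+y$ lies in $\cS'$, and its line contains the different point $Y$. By Lemma \ref{han} for $\cS\cup\cS'$, there are $O((|\cS|+|\cS'|)\log n)$ such pairs.
\end{itemize}

Summing over the orbits and adding the pairs that are not maximal, we find
\[
|Z|\wt(X_{j+1})\leq|Z|Q^{-2}\wt(X_j)+O\big(Q\wt(X_{j+1})\log n+\wt(X_j)\log n\big).
\]
For $n$ large, the term with $\wt(X_{j+1})$ on the right is at most half of the left side. The proposition follows on dividing by $|Z|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{estimate}]
For $n$ large we have $\wt(X_0)\leq(\cM^d)\,n\,(nQ^2)^{d-1}\leq n^dQ^{2d}$. Take $J=\lceil d/(2\delta)\rceil+d+1$, so that $Q^{2J}\geq n^dQ^{2d+2}$. Proposition \ref{decay} gives
\[
\wt(X_J)\ll(\log n)^{3J}Q^{-2},
\]
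which is less than $1$ for $n$ large. Every component has weight at least $1$, so $X_J$ is empty. In particular $x_0\notin X_J$, and there are $y_1,\dots,y_J\in Z$ with $x_0+y_1+\dots+y_J\notin H$. The sum of the $y_i$ lies in $A[\fa]$ for a product $\fa$ of at most $J$ distinct primes of $\cQ$. For $n$ large,
\[
\Nm\fa\leq(2Q)^J\leq2^Jn^{d/2+(d+2)\delta}\leq n^{d/2+4d\delta}.\qedhere
\]
\end{proof}

\section{Appendix: Integrality of theta functions}

We prove Proposition \ref{integral}. Here $\Lambda$ denotes any admissible ideal, and we write $\Theta_j(\phi)=\Theta(\phi_j\otimes\phi)$.

\subsection{The integral structure}

The module $H^0(\cA_\Lambda,\cL_\Lambda)$ is free, its formation commutes with base change, and it is a lattice in $W^\Lambda$. It is stable under Mumford's theta group over $R$ (see \cite{Mu}). For $x\in\Lambda^\vee$, the operator $\rho(x)$ is a scalar multiple of an element of this group. The scalar is a unit, because $\rho(x)$ has finite order. By \eqref{span} the lattice is stable under $\End_R(W_R^\Lambda)$, so it is a scalar multiple of $W_R^\Lambda$. We rescale the identification of the complex fibre of the model with $\cL_\Lambda$ so that the two lattices are equal.

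If $\Lambda'\subset\Lambda$ is admissible, then $\cA_{\Lambda'}\to\cA_\Lambda$ is an \'etale isogeny and $\cL_{\Lambda'}$ is the pullback of $\cL_\Lambda$. The two normalizations agree, as one sees by taking invariants under the kernel.

\subsection{The period}

Evaluation of theta functions at $0$ identifies the fibre of $\cL_\Lambda$ along the zero section with $c_0R\subset\CC$. The number $c_0$ does not depend on $\Lambda$.

\begin{Lem}\label{period}
We have $c_0^2\sim\pi^{-d}\prod_\sigma\Omega_\sigma$.
\end{Lem}

\begin{proof}
We use the following theorem of Moret-Bailly \cite{MB}. For a principally polarized abelian scheme of relative dimension $d$ with an even symmetric theta divisor $\Delta$, there is an isomorphism, compatible with base change, from $(0^*\OO(\Delta))^{\otimes8}$ to the fourth power of the bundle of invariant $d$-forms. Over $\CC$, in the coordinates $\zeta_i$ of a period matrix, it sends the eighth power of the canonical section to
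\[
\pm(2\pi i)^{4d}\vartheta(0)^8(d\zeta_1\wedge\dots\wedge d\zeta_d)^{\otimes4},
\]
where $\vartheta$ is Riemann's theta function.

We apply this to the self-dual lattice $\Lambda_1=\OO_F\tau+\fd_F^{-1}$, which agrees with $\OO_K$ at $\ell$. Its Riemann theta function is $\vartheta_\phi$, where $\phi$ is the characteristic function of $\OO_F\otimes\widehat\ZZ$. This $\phi$ is primitive. So for admissible $\Lambda\subset\Lambda_1$, the bundle $\OO(\Delta)$ pulls back to $\cL_\Lambda$ with the normalization above. Hence $c_0^2\pi^d\,d\zeta_1\wedge\dots\wedge d\zeta_d$ generates the invariant $d$-forms over $R$.

The isogenies relating $\Lambda_1$ and $\OO_K$ have degree prime to $\ell$, so $\bigwedge_\sigma\Omega_\sigma dw_\sigma$ is another generator. The determinant of the change of coordinates from $w$ to $\zeta$ is a square root of the discriminant of $F$, which is a unit.
\end{proof}

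\subsection{Derivatives}

Let $I_0$ be the ideal of the zero section, and put $\cJ=\cL_\Lambda/I_0^{m+1}\cL_\Lambda$. This free $R$-module does not depend on $\Lambda$, because the isogenies are \'etale. The map $W_R\to\cJ$ is surjective. Indeed, if $b$ is a large integer prime to $\ell$, then $\cL_{b\Lambda}$ is a high power of an ample bundle, so its sections generate the $m$-jets on the special fibre.

The functional $\Theta_j(\phi)$ equals $i^{-|j|}\partial_w^j\vartheta_\phi(0)$ plus derivatives of lower order. So the dual $\cJ^*$ consists of those complex linear combinations of the $\Theta_j$, $|j|\leq m$, that take values in $R$ on $W_R$.

\begin{Lem}\label{split}
We have $\cJ^*=\bigoplus_{|j|\leq m}(\cJ^*\cap\CC\,\Theta_j)$.
\end{Lem}

\begin{proof}
Let $z\in\OO_K$ be prime to $\ell$, and put $t=z/\bar z$. By (W1) and (W3), the finite part of $\omega(t)$ preserves $W_R$. Since $\Theta$ is invariant under $T(F)$, this operator multiplies $\Theta_j$ by $\prod_\sigma\sigma(t)^{\mp(j_\sigma-k_\sigma)}$. It therefore acts on $\cJ^*$, and it is enough to show that these characters are distinct modulo $\fm$.

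If the characters for $j$ and $j'$ are congruent, then
\[
\prod_\sigma\sigma(z)^{j_\sigma}\bar\sigma(z)^{j'_\sigma}\equiv\prod_\sigma\sigma(z)^{j'_\sigma}\bar\sigma(z)^{j_\sigma}\pmod\fm
\]
for all $z\in(\OO_K/\ell)^\times$. Since $\ell$ is unramified, the $2d$ embeddings of $K$ reduce to the distinct Frobenius twists of embeddings of the residue fields above $\ell$. All exponents lie between $0$ and $m\leq\ell-2$. The uniqueness of digits in base $\ell$ gives $j=j'$.
\end{proof}

The module $I_0^m\cL_\Lambda/I_0^{m+1}\cL_\Lambda$ has the basis $c_0\prod_\sigma(\Omega_\sigma w_\sigma)^{j_\sigma}$, $|j|=m$, and $\cJ^*$ maps onto its dual. Among the $\Theta_j$, only $\Theta_k$ is nonzero on the basis element with index $k$. Its value there is $i^{-m}c_0\prod_\sigma k_\sigma!\,\Omega_\sigma^{k_\sigma}$. We put
\[
c_k=c_0\prod_\sigma\Omega_\sigma^{k_\sigma}.
\]
By Lemma \ref{split}, $\theta=c_k^{-1}\Theta_k$ generates $\cJ^*\cap\CC\,\Theta_k$. So it takes values in $R$ on $W_R$, and it is a derivative of order $m$ at $0$. Lemma \ref{period} gives the stated value of $c_k^2$.

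Finally, let $w$ be a finite adele with $w_\ell=0$. Choose an admissible $\Lambda'\subset\Lambda$ such that $w\in\Lambda'^\vee\otimes\widehat\ZZ$. Then $\rho(w)$ is an automorphism of $\cL_{\Lambda'}$ over $R$ which lifts the translation by $-w$. So $\theta\circ\rho(w)$ is a derivative of order $m$ at the point $-w$ of $\cA_{\Lambda'}$. Since $\cA_{\Lambda'}\to\cA_\Lambda$ is \'etale, the same is true on $\cA_\Lambda$. This completes the proof of Proposition \ref{integral}.

\end{document}
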